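# A lower bound for the transcendence degree of the periods of a 1-motive

Claude

*Autonomous unpublished manuscript*

Introduction
1. Background on 1-motives and the defect of a subspace
2. Theta functions on the universal extension
3. Study of the sections along V
4. Proof of the main theorem
5. Proofs of the corollaries

Bibliography

## Introduction

Let $M=[X\to G]$ be a complex 1-motive, where $G$ is an extension of an abelian variety $A$ by a torus. Let $H$ be its rational Betti realization, of dimension $m$, with weight filtration $W_*$ and Hodge subspace $F=F^0H_{\mathbb C}$. If $M$ is defined over $k\subset\mathbb C$, its de Rham realization is a $k$-structure on $H_{\mathbb C}$. The periods of $M$ are the coordinates of $H$ in that structure.

The Grothendieck–André conjecture ([A04], [B02]) predicts that $k$ and the periods generate a field of transcendence degree at least $\dim\mathcal G_{\rm mot}(M)$. The contribution of the unipotent radical to this dimension is given by a theorem of Deligne proved in [B03] (see also [B26]). This paper concerns the other side of the inequality. We show that *the transcendence degree is large whenever $H$ contains a rational subspace which is almost compatible with the Hodge and weight filtrations, but far from every sub-1-motive.*

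The *defect* of a rational subspace $V\subset H$ is
$$\delta(V)=\dim{\rm Gr}^W_0V+\tfrac12\dim{\rm Gr}^W_{-1}V-\dim(V_{\mathbb C}\cap F).$$
It vanishes exactly on Hodge substructures. We call $V$ *semistable* if every Hodge substructure $B\subset H$ satisfies
$$\dim(V\cap B)\le \frac{\dim V}{m}\dim B. \tag{S}$$
We call it *firmly semistable* if (S) persists for 1-motives exponentially close to $M$ (see 1.3). The two notions agree if $M$ is defined over $\overline{\mathbb Q}$, and also if $F$ has a basis in $H\otimes\overline{\mathbb Q}$.

The proof runs as follows. On the universal vector extension of $M$ we construct sections whose degree in the directions of weight $0,-1,-2$ is adapted to multiplication by an integer $N$. The Heisenberg structure underlying the $\Sigma$-torsor of [B03] controls their arithmetic. We then show that making such a section smaller than $e^{-U}$ along $V$ takes a number of conditions that grows only like $U^{\delta(V)}$. A zero estimate and a criterion of algebraic independence finish the argument.

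**0.1. Main theorem.** *Let $M$ be a 1-motive over a subfield $k$ of $\mathbb C$. Let $V\subset H$ be firmly semistable, of dimension $v$ with $0<v<m$. If $V_{\mathbb C}$ is defined over $k$ in the de Rham realization, then*
$${\rm tr.deg}_{\mathbb Q}\,k\ \ge\ \frac{v\,(m-v)}{m\,\delta(V)}.$$
*In particular, the bound holds for every field of definition of $M$ that contains its periods.*

All three weights are allowed, and $A$ may have transcendental moduli. The first corollary uses both features. Let $\theta(z)$ be Jacobi's odd theta function for the lattice $\mathbb Z+\mathbb Z\tau$.

**0.2. Corollary.** *If $\tau$ is a cubic algebraic number in the upper half-plane, at least six of the nine numbers*
$$\pi,\quad e^{2\pi i\tau},\quad e^{2\pi i\tau^2},\quad E_2(\tau),\quad E_4(\tau),\quad E_6(\tau),\quad \theta(\tau^2),\quad\theta'(\tau^2),\quad\theta''(\tau^2)$$
*are algebraically independent.*

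The conjecture predicts nine, of which the reductive quotient accounts for four. Nesterenko's theorem [N96] gives three.

**0.3. Corollary.** *Let $K$ be a Galois CM field of degree $2n\ge4$ having a primitive CM type. The 1-motive attached to $K$ in 5.2 has a Mumford–Tate group of dimension at most $4n+1$, with non-commutative unipotent radical of dimension $3n$. Every field of definition containing its periods has transcendence degree at least $2n$.*

**0.4. Corollary.** *Let $A$ be a simple principally polarized abelian variety of dimension $g$ over $\overline{\mathbb Q}$. Let $\vartheta$ be the Riemann theta function of a symplectic basis, written in algebraic coordinates on ${\rm Lie}\,A$. Let $u_1,\dots,u_n$ be logarithms of $\mathbb Z$-independent algebraic points. The Taylor coefficients of $\vartheta$ at the points $0$, $u_i$, $u_i+u_j$ generate a field of transcendence degree at least $1+n/g$.*

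**0.5. Corollary.** *Let $A$ be an abelian variety over $\overline{\mathbb Q}$ whose endomorphism algebra is a CM field of degree $2n$. Let $(p_i,q_i)_{1\le i\le n}$ be its signatures, with $p_i+q_i=\mu\ge2$. The periods of $A$ generate a field of transcendence degree at least $n(\mu^2-1)/(2\sum p_iq_i)$.*

On a unitary Shimura curve this last bound is $3n/2$, half the dimension of the derived group.

These results fall short of the conjecture itself. Also, firmness is a Diophantine hypothesis which I have not removed in general. It is verified in all four corollaries, so they are unconditional.

The closest earlier work I know is Waldschmidt's theorem on large transcendence degree for algebraic groups [W86], which already exploits periods lying in an analytic subgroup. See also [Di89] and [RW97]. Several special cases of 0.1 are classical:

- For $k=\overline{\mathbb Q}$ it follows from Wüstholz's theorem [HW22].
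- For a line in $H_1$ of an elliptic curve over $\overline{\mathbb Q}$ it is Schneider's theorem on $\eta/\omega$, which Chudnovsky strengthened to transcendence degree two [C84].
- For the toric 1-motive with logarithms $x_iy_j$ it is Philippon's bound $d\ell/(d+\ell)$ [P86a].

The box-principle construction of the auxiliary function comes from [W81]. The use of derivatives of theta functions as sections on the universal extension is borrowed from [MM74] and [Mo99]. A proof of Schanuel's conjecture and independence results for CM periods have recently been announced (see [X26a], [X26b]). I have not examined them and do not use them.

Section 1 collects the definitions and two theorems of Philippon. Section 2 constructs the sections, and Section 3 contains the analytic count. The theorem is proved in Section 4 and the corollaries in Section 5.

Throughout, $k$ is algebraically closed, which costs nothing. The letter $c$ denotes positive constants independent of the large parameters.

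## 1. Background on 1-motives and the defect of a subspace

**1.1.** Let $\ell$ be the rank of $X$, let $d$ be the rank of the character group $X^*$ of the torus, and put $g=\dim A$. Then $m=\ell+2g+d$.

Let $A^\natural$ be the universal vector extension of $A$. The universal extension of $M$ is $u^\natural:X\to\Gamma$, where
$$\Gamma\simeq (X\otimes\mathbb G_a)\times(G\times_AA^\natural).$$
By [D74], §10.1, the de Rham realization is ${\rm Lie}\,\Gamma$. We have $\Gamma(\mathbb C)=H_{\mathbb C}/\Lambda$ with $\Lambda=W_{-1}H_{\mathbb Z}$, and the exponential induces $u^\natural$ on $H_{\mathbb Z}/\Lambda=X$. The subspace $F$ is the Lie algebra of $\ker(\Gamma\to G)$.

**1.2.** The graded pieces of $V_{\mathbb C}\cap F$ have dimensions at most $\dim{\rm Gr}_0V$, $\frac12\dim{\rm Gr}_{-1}V$ and $0$. Hence $\delta(V)\ge0$, with equality exactly when $V$ is a Hodge substructure. Inequality (S) is equivalent to
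$$m-\dim(V+B)\le\frac{m-v}{m}\,(m-\dim B).\tag{S$'$}$$

Suppose $V$ is semistable and $0<v<m$. Then $V$ is not a Hodge substructure, so $\delta(V)>0$. Testing the substructures $V\cap W_{-2}$ and $V+W_{-1}$ gives
$$V\cap W_{-2}=0,\qquad V+W_{-1}=H.\tag{1.2.1}$$

Among the nonzero substructures maximizing $\dim(V\cap B)/\dim B$ there is a largest one. So if a number field acts on the Hodge structure $H$ and preserves $V$, it suffices to test (S) on substructures stable under that field.

**1.3.** A subspace of $H$ has *height at most $h$* if it is spanned by vectors of $H_{\mathbb Z}$ of norm at most $h$. Intersections, annihilators and images under fixed maps change heights at most polynomially.

Spread $M$ out over a finitely generated ring $R\subset\mathbb C$ such that $S={\rm Spec}(R\otimes\mathbb Q)$ is smooth. Let $s_0\in S(\mathbb C)$ be the tautological point. For $s$ near $s_0$, the fibre $M_s$ defines a Hodge subspace $F_s$ of the same space $H_{\mathbb C}$.

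We call $V$ *firmly semistable* if the following holds for every $\varepsilon>0$ and all sufficiently large $h$. Inequality (S) is true for each $B$ of height at most $h$ which is a Hodge substructure of $(H,F_s)$ for some $s$ within distance $\exp(-h^\varepsilon)$ of $s_0$.

This does not depend on the model. Indeed, two models are dominated by a third through maps that are submersions at the tautological point.

**1.4. Lemma.**

1. *If $M$ is defined over $\overline{\mathbb Q}$, or if $F$ has a basis in $H\otimes\overline{\mathbb Q}$, every semistable subspace is firmly semistable.*
2. *The hypotheses of 0.1 pass from $(M,V)$ to the Cartier dual $(M^*,V^\perp)$ and to the powers $(M^n,V^n)$. Moreover $\delta(V^\perp)=\delta(V)$ and $\delta(V^n)=n\delta(V)$.*

PROOF. (1) In the first case take $S$ finite. In the second, let $B$ and $s$ be as in 1.3. The vanishing of the defect of $B$ for $F_s$ is expressed by the vanishing of minors formed from bases of $B$ and $F_s$. At $s_0$ these minors lie in a fixed number field. They have bounded denominators, conjugates bounded by $h^c$, and absolute value at most $h^c\exp(-h^\varepsilon)$. So they vanish, and $B$ is a Hodge substructure for $F$.

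(2) The comparison isomorphisms of $M$ and $M^*$ are dual up to the factor $2\pi i$, and the Hodge subspace of $M^*$ is $F^\perp$. A dimension count gives $\delta(V^\perp)=\delta(V)$, and $B\mapsto B^\perp$ exchanges (S) and (S′).

For $B\subset H^n$, let $B_i$ be the $i$-th projection of $B\cap(H^i\times0)$. Then $\dim B=\sum\dim B_i$ and $\dim(V^n\cap B)\le\sum\dim(V\cap B_i)$. Apply (S) to each $B_i$. ∎

**1.5.** We use two theorems of Philippon.

**Criterion** (a special case of [P86a], Théorème 2.11). *Let $s_0\in\mathbb C^n$ and $\kappa>0$. Suppose that for every large $\Delta$ there is a finite family of integer polynomials with the following properties. Their degrees and logarithmic heights are at most $\Delta$, their absolute values at $s_0$ are at most $\exp(-\Delta^{1+\kappa})$, and they have no common zero within distance $e^{-\Delta}$ of $s_0$. Then ${\rm tr.deg}\,\mathbb Q(s_0)\ge\kappa$.*

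**Zero estimate** ([P86b], Théorème 2.1). *Let $\Gamma$ be a connected commutative complex algebraic group of dimension $m$ in a projective space. Let $\mathcal V\subset{\rm Lie}\,\Gamma$ be a subspace and $\Sigma\subset\Gamma$ a finite set containing $0$. Suppose a form of degree $c_1T$ is not identically zero on $\Gamma$ and vanishes to order greater than $mT$ along $\mathcal V$ at all sums of $m$ points of $\Sigma$. Then there is a connected algebraic subgroup $\Gamma'\ne\Gamma$ with*
$${\rm card}\big((\Sigma+\Gamma')/\Gamma'\big)\cdot\deg\Gamma'\cdot T^{\dim(\mathcal V+{\rm Lie}\,\Gamma')}\le c_0T^m.$$
*The constant $c_0\ge1$ depends only on $c_1$, $m$, $\deg\Gamma$ and the degrees of the addition formulas.*

## 2. Theta functions on the universal extension

**2.1.** Let $\mathcal L$ be the fourth power of a symmetric ample line bundle on $A$, rigidified at the origin. Choose a $k$-basis $(\varphi_j)$ of its sections with $\varphi_0,\dots,\varphi_g$ algebraically independent. We also write $\mathcal L$ for its pull-backs.

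On $H_A={\rm Lie}\,A^\natural(\mathbb C)=\overline{F_A}\oplus F_A$, let $\langle\ ,\ \rangle$ be the bilinear extension of $2\pi i$ times the alternating Riemann form of $\mathcal L$. Write $z=z^++z^-$ in this decomposition. We represent the section with Appell–Humbert theta function $\vartheta$ by
$$\varphi(z)=e^{\langle z^-,z^+\rangle/2}\vartheta(z^+).$$
Put
$$\varphi^a(z)=e^{\langle a,z\rangle/2}\varphi(z+a),\qquad \nabla_\xi=\partial_\xi-\tfrac12\langle\xi,z\rangle .$$
On $\mathcal L^L$ the form is multiplied by $L$.

Direct calculation gives the following rules:

- The operations $\varphi\mapsto\varphi^a$ commute with $\nabla$, and $(\varphi^b)^a=e^{\langle b,a\rangle/2}\varphi^{a+b}$.
- We have $[\nabla_\xi,\nabla_{\xi'}]=\langle\xi,\xi'\rangle$.
- Sections on $A^\natural$ satisfy $\varphi^\lambda=\varphi$ for all periods $\lambda$. Those coming from $A$ are killed by $\nabla_\xi$ for $\xi\in F_A$.

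The connection $\nabla$ on $A^\natural$ is algebraic. Since $A^\natural$ has only constant regular functions, any two algebraic connections differ by an invariant form. So $\nabla$ is the only one compatible with $[-1]$, and is therefore defined over $k$.

The Taylor coefficients of $\varphi^a$ at $0$ are symmetrized covariant derivatives of $\varphi$ at $a$. Hence, if $\exp a\in A^\natural(k)$, there is a unique class $\gamma(a)\in\mathbb C^\times/k^\times$ such that all $\gamma(a)\varphi_j^a$ have Taylor coefficients in $k$.

The theorem of the cube and projective normality give forms $P_{ij}$ of bidegree $(2,2)$ over $k$ such that
$$\varphi_i^{a+b}(z+z')\,\varphi_j^{a-b}(z-z')=P_{ij}\big(\varphi^a(z),\varphi^b(z')\big).\tag{2.1.1}$$
Thus $\gamma$ satisfies the parallelogram law. Since $\mathbb C^\times/k^\times$ is uniquely divisible, $\gamma$ is a quadratic form.

**2.2.** The functions on $G$ of weight $\chi\in X^*$ are sections of a line bundle $\mathcal N_\chi\in{\rm Pic}^0A$. Choose a homomorphism $b:X^*\to H_A$ with $\exp b(\chi)\in A^\natural(k)$, such that $\mathcal L\otimes\mathcal N_\chi$ is the pull-back of $\mathcal L$ under translation by $b(\chi)$.

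Then $\nabla$ induces flat connections on the $\mathcal N_\chi$ over $A^\natural$. They give $k$-rational coordinates
$$\xi=(\eta,z,t)\in X_{\mathbb C}\oplus H_A\oplus{\rm Hom}(X^*,\mathbb C)=H_{\mathbb C}.$$
In these coordinates $F=X_{\mathbb C}\oplus F_A$, and the sections of $\mathcal L$ on $G$ of weight $\chi$ are spanned by the functions $e^{\chi(t)}\varphi_j^{b(\chi)}(z)$.

Choose complex quadratic forms $q_1$ on $H$ and $q_2$ on $X^*$ such that $e^{q_1(x)}$ and $e^{q_2(\chi)}$ represent $\gamma(z(x))$ and $\gamma(b(\chi))$. For $\omega=(x,\chi)\in H\oplus X^*$, put
$$q(\omega)=q_1(x)+q_2(\chi)+\chi(t(x))+\tfrac12\langle b(\chi),z(x)\rangle,$$
$$\Psi_{\omega,j}(\xi)=e^{q(\omega)+\chi(t)}\,\varphi_j^{\,z(x)+b(\chi)}(z).$$

The $\Psi_{(0,\chi),j}$ form a $k$-basis of the sections of weight $\chi$. The number $q_1(x)$ singles out a $k$-basis of the fibre of $\mathcal L$ at $\exp x\in\Gamma(k)$. In the frame obtained from it by radial parallel transport, a section $f$ of $\mathcal L^L$ has the expansion
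$$f_x(\xi)=e^{Lq_1(x)+L\langle z(x),z\rangle/2}f(x+\xi).\tag{2.2.1}$$
For $f=\Psi_{(0,\chi),j}$ this expansion is $\Psi_{(x,\chi),j}$. So every $\Psi_{\omega,j}$ has Taylor coefficients in $k$.

Because $q$ is quadratic, (2.1.1) gives
$$\Psi_{\omega+\omega',i}(2\xi)\,\Psi_{\omega-\omega',j}(0)=P_{ij}\big(\Psi_\omega(\xi),\Psi_{\omega'}(\xi)\big).\tag{2.2.2}$$

**2.3.** Fix a power of two $D$, to be specified in 4.1. Fix a basis of $X^*$ and a basis of $H_{\mathbb Z}$ extending one of $\Lambda$. They give a basis of $D^{-1}H_{\mathbb Z}\oplus X^*$. Call an index $\omega$ *elementary* if its coordinates in this basis are $0$ or $1$.

The elementary $\Psi_{\omega,j}$ and the coordinates of $\xi$ lie in a finitely generated $k$-algebra of germs stable under partial derivatives. To obtain one, pull back affine charts of the frame bundle of $\mathcal L$ by radial parallel transport, and adjoin the coordinates. Each $\partial_\xi$ then acts as a horizontal vector field plus a linear function times the Euler field.

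Choose a finitely generated ring $R\subset k$ over which all these data extend. This includes $V_{\mathbb C}$, a projective embedding of $\Gamma$ with addition formulas, and the differential equations and initial values of the germs just described. For each elementary $\omega$, invert one nonzero value $\Psi_{\omega,j}(0)$. We localize $R$ so that all the open conditions used below hold in every fibre.

An element of a ring with fixed generators has *size at most $\Delta$* if it is an integer polynomial in them of degree and logarithmic length at most $\Delta$.

Apply (2.2.2) to the decomposition $\omega=\lceil\omega/2\rceil+\lfloor\omega/2\rfloor$, whose two terms have elementary difference. Induction, with the recurrence $\Delta_{i+1}\le4\Delta_i+c$, gives:

**(2.3.1)** *If $\omega$ has coordinates in $[0,2^i]$, then $\Psi_{\omega,j}(2^i\xi)$ is a homogeneous polynomial over $R$ of degree $4^i$ in the elementary functions, of total size $O(4^i)$. If $\omega\in X^*$, only elementary indices in $X^*$ occur.*

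The $P_{ij}$ have no common zero on any fibre of $A\times A$. So the same induction shows that, for each such $\omega$, the values $\Psi_{\omega,j}(0)$ generate the unit ideal of $R$. Consequently the bases chosen in 2.2, both of the fibres of $\mathcal L$ and of the sections of weight $\chi$, remain bases at every $s\in S(\mathbb C)$. The expansions (2.2.1) therefore commute with specialization.

**2.4.** Let $N$ be a large power of two, let $L\ge2$ be even, and put $T=LN^2$. Choose $k$-rational directions $\xi_1,\dots,\xi_g$ complementary to $F_A$ in $H_A$. For every $\chi$ with coordinates in $[0,LN/2]$, fix a decomposition $\chi=\chi_1+\dots+\chi_{L/2}$ whose terms have coordinates in $[0,N]$.

The *basic sections* of $\mathcal L^L$ on $\Gamma$ are
$$\eta^\alpha\,\nabla_{\xi_1}^{\beta_1}\cdots\nabla_{\xi_g}^{\beta_g}\Big(\varphi_0^{\nu_0}\cdots\varphi_g^{\nu_g}\prod_{i=1}^{L/2}\Psi_{(0,\chi_i),0}\Big),\qquad |\alpha|,|\beta|\le T,\quad|\nu|=L/2 .$$
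Their number $I$ satisfies
$$I\gg T^{\ell+g}L^g(LN)^d=T^mN^{-(m-\ell)}.\tag{2.4.1}$$
An *admissible section* is a nontrivial integer combination of them with coefficients of absolute value at most $e^T$.

Let $\Xi$ be the set of $x\in D^{-1}H_{\mathbb Z}$ whose coordinates in the basis of $H_{\mathbb Z}$ lie in $[0,N]$.

Let $f^\flat$ be the expression of $f$ in the Appell–Humbert frame. The canonical norm of $f$ is the $\Lambda$-periodic function
$$\|f\|=|f^\flat|e^{-L\mathfrak h},$$
where $\mathfrak h$ is the pull-back to $H_{\mathbb C}$ of a positive definite Hermitian form on ${\rm Lie}\,A$.

**2.5. Proposition.** *Let $f$ be admissible.*

1. *For every $s\in S(\mathbb C)$, the specialization $f_s$ is nonzero.*
2. *There is a form of degree $c_1T$, not identically zero on $\Gamma_s$, whose divisor contains that of $[N]^*f_s$. The constant $c_1$ does not depend on $s$, $N$, $L$ or $D$.*
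3. *For $x\in\Xi$, the derivatives of $f_x$ at $0$ of order at most $mT$, along a fixed $R$-basis of $V_{\mathbb C}$, are elements of $R$ of size $O(T\log T)$.*
4. *The function $f^\flat$ is polynomial of degree at most $2T$ along $F$. For $\xi\in H_{\mathbb C}$ and $y\in F$,*
$$\log\|f\|(\xi+y)\le cT\log T+cL\,{\rm dist}(\xi,\Lambda_{\mathbb R})^2+2T\log(1+|y|).$$

PROOF. (1) A linear relation between basic sections splits according to $\alpha$ and the torus weight $\chi$. It then reads $\sum_\beta\nabla^\beta f_\beta=0$, where the $f_\beta$ are killed by the directions of $F_A$. The form $\langle\ ,\ \rangle$ pairs $F_A$ perfectly with the span of the $\xi_i$. Applying the dual monomial of derivatives for a $\beta$ of largest length shows that $f_\beta=0$. Finally, the monomials in $\varphi_0,\dots,\varphi_g$ are linearly independent.

(2) By (2.3.1), the expression in parentheses in 2.4, evaluated at $N\xi$, is a form of degree $T$ in the elementary $\Psi_{(0,\chi),j}$.

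The open set $\{\varphi_0\ne0\}\subset\Gamma$ is affine. Its ring is stable under invariant derivations and contains the $\nabla_{\xi_i}\varphi_0/\varphi_0$. Since $[N]^*$ commutes with $\nabla$ up to the factor $N$, the function $[N]^*f/\varphi_0^T$ is a polynomial of degree $O(T)$ in fixed generators of this ring.

Write these generators as quotients of forms, with a common denominator that vanishes on the divisor of $\varphi_0$. Clearing denominators gives the required form. The generators do not involve $D$.

(3) The function $f_x$ is obtained from $f$ by replacing $\eta$ by $\eta(x)+\eta$ and each index $(0,\chi)$ by $(x,\chi)$. Apply (2.3.1) with $2^i=DN$. We must then differentiate a polynomial of size $O(T)$ at most $O(T)$ times in the differential ring of 2.3. The result has size $O(T\log T)$.

(4) Each $\nabla_{\xi_i}$ raises the degree along $F$ by at most one. The elementary functions are entire and bounded by $\exp(c+c|\xi|^2)$. So (2.3.1) and Cauchy's inequalities give
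$$\log\|f\|(\xi)\le cT\log T+cT|\xi|^2/N^2.$$
Periodicity replaces $|\xi|$ by the distance to $\Lambda_{\mathbb R}$. The last term of the estimate comes from the degree bound along $F$. ∎

## 3. Study of the sections along V

**3.1.** Let $V$ be semistable with $0<v<m$, and write $\delta=\delta(V)$. Put $P=V\cap W_{-1}$. By (1.2.1) its dimension is $p=v-\ell$. Let $F_V=V_{\mathbb C}\cap F$ and $F_P=P_{\mathbb C}\cap F$ have dimensions $e$ and $e'$.

Choose a real subspace $P'\subset P_{\mathbb R}$ of dimension $r=p-2e'$, and a complex subspace $C$, such that
$$P_{\mathbb C}=F_P\oplus\overline{F_P}\oplus P'_{\mathbb C},\qquad V_{\mathbb C}=F_V\oplus\overline{F_P}\oplus P'_{\mathbb C}\oplus C .$$
The form $\mathfrak h$ is definite on $\overline{F_P}$, so we may take $C$ orthogonal to $\overline{F_P}$ for $\mathfrak h$. We have
$$\delta=v-e-\frac p2=\dim C+\frac r2,\qquad V_{\mathbb C}=P_{\mathbb R}\oplus F_V\oplus iP'\oplus C .\tag{3.1.1}$$

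**3.2. Proposition.** *Let $U=T^{1+\kappa}$ with $\kappa>0$ fixed. There are*
$$J\ll T^vN^{-p}(U/T)^{\delta}$$
*linear functionals, bounded by $e^{cT\log T}$ on admissible sections, with the following property for large $N$. If they all have absolute value at most $e^{-2U}$ on an admissible $f$, then $\|f\|\le e^{-U/2}$ on the unit ball of $x+V_{\mathbb C}$ centred at $x$, for every $x\in\Xi$.*

PROOF. By (1.2.1), each $x\in\Xi$ is congruent modulo $\Lambda$ to $x_0+x'$, where $x_0$ belongs to a fixed finite set and $x'\in V$ has norm $O(N)$. We treat one $x_0$. Put
$$\Omega_\rho=x_0+P_{\mathbb R}+\{\,y+i\nu+\gamma\ :\ y\in F_V,\ \nu\in P',\ \gamma\in C,\ |y|\le T,\ |\nu|\le\rho,\ |\gamma|\le c_2N\,\},$$
and let $\mu(\rho)$ be the maximum of $\|f\|$ on $\Omega_\rho$. For suitable $c_2$, the balls in question lie in $\Omega_{c_2N}$ modulo $\Lambda$. Put $\mu_0=\max(\mu(0),e^{-U})$.

*Step 1: growth in the directions $iP'$.* For a unit vector $\nu\in P'$, the function
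$$\zeta\longmapsto\log\|f\|(\xi+\zeta\nu)+2L\,\mathfrak h(\nu)({\rm Im}\,\zeta)^2$$
is subharmonic. By 2.5(4), $\log\mu(\sqrt{U/L})\le cU$. The three lines theorem, applied for each $\xi\in\Omega_0$, gives
$$\log\mu(\rho)\le\log\mu_0+c\rho\sqrt{UL}\qquad(0\le\rho\le\sqrt{U/L}).\tag{3.2.1}$$
For $\rho=c_2N$ the last term is $O(\sqrt{UT})=o(U)$. So it suffices to force $\mu(0)\le e^{-U}$.

*Step 2: the functionals.* Put $\rho_0=\sqrt{L/U}$. Fix a bounded fundamental domain for $\Lambda\cap P$ in $P_{\mathbb R}$. Choose a $\rho_0$-net, with $O(\rho_0^{-r})$ points, in its projection to $P'$. For each point $\nu_*$ of the net consider
$$\phi(w,\nu,y,\gamma)=f^\flat(x_0+\nu_*+w+\nu+y+\gamma)$$
on $\overline{F_P}\times P'_{\mathbb C}\times F_V\times C$. Rescale the four groups of coordinates by $c$, $c$, $cT$ and $cN$, so that the point used in Step 3 lies in the unit polydisc.

Our functionals are the Taylor coefficients of $\phi$ at $0$ of degree at most $c_3L$ in $(w,\nu)$, at most $2T$ in $y$, and at most $U$ in $\gamma$. They are bounded as required, by 2.5(4) and Cauchy's inequalities. By (3.1.1), their number is
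$$J\ll(U/L)^{r/2}L^{e'+r}T^eU^{\dim C}=L^{p/2}T^eU^\delta=T^vN^{-p}(U/T)^\delta .$$

*Step 3: they control the maximum.* Suppose $\mu(0)>e^{-U}$. By periodicity the maximum on $\Omega_0$ is attained at a point
$$\xi(1)=x_0+(w+\bar w+\nu_*+\nu)+y+\gamma,$$
where $w\in\overline{F_P}$ is bounded and $\nu\in P'$ satisfies $|\nu|\le\rho_0$. For $|\zeta|\le2$, put
$$\xi(\zeta)=x_0+\nu_*+\zeta(w+\nu)+(y+\bar w)+\gamma .$$

In the real decomposition (3.1.1), this point has $iP'$-component of norm at most $2\rho_0$ and $F_V$-component of norm at most $T+c$. Enlarging the radius in $F_V$ from $T$ to $T+c$ multiplies the maximum by at most $(1+c/T)^{2T}=O(1)$. Thus (3.2.1) gives
$$\|f\|(\xi(\zeta))\le e^{cL}\,\|f\|(\xi(1)).$$

The difference $\mathfrak h(\xi(\zeta))-\mathfrak h(\xi(1))$ is bounded. Indeed, $\mathfrak h$ kills $F$, the vectors $w$ and $\gamma$ are orthogonal, and $|\nu||\gamma|\ll\sqrt{T/U}$. Hence
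$$|f^\flat(\xi(\zeta))|\le e^{cL}|f^\flat(\xi(1))|\qquad(|\zeta|\le2).$$

For $c_3$ large, truncating the series in $\zeta$ at degree $c_3L$ changes its value at $1$ by at most half its absolute value. Therefore
$$\mu(0)\le|f^\flat(\xi(1))|\le2\,|\phi^*(w,\nu,y+\bar w,\gamma)|,$$
where $\phi^*$ is the truncation of $\phi$ at degree $c_3L$ in $(w,\nu)$.

The function $\phi^*$ remains bounded by $e^{cT\log T}$ when $\gamma$ is multiplied by a complex number of modulus at most $e^2$. So its terms of degree greater than $U$ in $\gamma$ contribute at most $e^{cT\log T-2U}$. The other terms contribute at most $Je^{-2U}$. This gives $\mu(0)<e^{-U}$, a contradiction. ∎

## 4. Proof of the main theorem

**4.1. Parameters.** It suffices to prove the weaker bound
$${\rm tr.deg}\,k\ge\frac{v(m-v)}{m(\delta+1)}.\tag{4.1.1}$$
Indeed, by 1.4(2) we may apply it to $(M^n,V^n)$ and let $n$ tend to infinity. By duality we may also assume $v\ge m/2$.

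Let $c_0$ be the constant of the zero estimate for the degree in 2.5(2). It is independent of $s$ and $D$. Choose $D>2mc_0$, and then choose $R$. Fix $\kappa>0$ smaller than the right side of (4.1.1), and put
$$L=2\big\lfloor N^{m/(m-v)-2}\big\rfloor,\qquad T=LN^2,\qquad U=T^{1+\kappa}.$$
Then $N^{m/(m-v)}\le T\le2N^{m/(m-v)}$.

**4.2. The auxiliary section.** By (2.4.1) and 3.2,
$$\frac{TI}{UJ}\gg(T/N)^{m-v}(U/T)^{-\delta-1}\gg T^{\,v(m-v)/m-\kappa(\delta+1)},$$
which tends to infinity.

There are at least $e^{TI}$ combinations of basic sections with integer coefficients in $[0,e^T]$. Their images under the $J$ functionals lie in at most $e^{7UJ}$ cells of diameter $e^{-2U}$ for the maximum norm. So two of them lie in the same cell. Their difference is an admissible $f$ to which 3.2 applies.

Let $\mathcal F\subset R$ be the family of derivatives in 2.5(3). Its elements have size $O(T\log T)$. On the unit ball, $|f_x(\xi)|$ and $\|f\|(x+\xi)$ differ by a factor at most $e^{cT}$. Cauchy's inequalities therefore bound the elements of $\mathcal F$ at $s_0$ by $e^{-U/3}$.

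**4.3. Lemma.** *For large $N$, the family $\mathcal F$ has no common zero $s\in S(\mathbb C)$ within distance $e^{-T}$ of $s_0$.*

PROOF. Suppose $s$ is such a zero. Identify $\Gamma_s(\mathbb C)$ with $H_{\mathbb C}/\Lambda$. Let $V_s\subset H_{\mathbb C}$ be the specialization of the de Rham subspace $V_{\mathbb C}$. It lies within $O(e^{-T})$ of $V_{\mathbb C}$.

Let $\Sigma$ consist of the points $\exp(x/N)$, where $x\in D^{-1}H_{\mathbb Z}$ has $X$-coordinates in $[0,N/m]$. This is a finite set stable under $\Gamma_s[DN]$. Multiplication by $N$ sends every sum of $m$ of its points into $\exp\Xi$. By 2.5(1) and 2.5(2), the zero estimate applies to $\Sigma$ and $V_s$. It gives a connected subgroup $\Gamma'\ne\Gamma_s$, of degree at most $c_0T^m$.

*The associated Hodge substructure.* Put $\Lambda'=\Lambda\cap{\rm Lie}\,\Gamma'$. Let $X'$ be generated by those $x\in X$ whose coordinates have absolute value at most $DN$ and for which $u_s^\natural(x)\in\Gamma'$. Let $B$ be spanned by the elements of $H_{\mathbb Z}\cap{\rm Lie}\,\Gamma'$ lying above $X'$.

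If $G'$ is the image of $\Gamma'$ in $G_s$, the kernel of $\Gamma'\to G'$ is a vector group. So $B$ is the realization of the sub-1-motive $[X'\to G']$ of $M_s$. In particular,
$$\dim B={\rm rk}\,\Lambda'+{\rm rk}\,X'\le\dim\Gamma'<m .$$

The image of $\Gamma_s[DN]$ modulo $\Gamma'$ has $(DN)^{{\rm rk}(\Lambda/\Lambda')}$ elements. The image of $\Sigma$ modulo $\Gamma'+\Gamma_s[DN]$ has at least $(DN/m)^{{\rm rk}(X/X')}$ elements, as one sees by multiplying by $DN$. Hence
$$(DN/m)^{m-\dim B}\;T^{\dim(V_s+B_{\mathbb C})}\le c_0T^m.\tag{4.3.1}$$

*Its height.* Consider the unit tube around the real torus $\Lambda'_{\mathbb R}/\Lambda'$ in $\Gamma'$. Its flat volume is a constant times the covolume of $\Lambda'$. It lies in a fixed compact subset of $H_{\mathbb C}/\Lambda$, where the flat and Fubini–Study metrics are comparable, uniformly for $s$ near $s_0$. Thus the covolume is $O(\deg\Gamma')$. By Minkowski's theorem, $\Lambda'$ has a basis of norm $O(T^m)$.

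The subspace $F_s\cap(\overline{F_s}+W_{-2})$ maps isomorphically onto $X_{\mathbb C}$. Taking real parts gives a splitting $X_{\mathbb R}\to H_{\mathbb R}$ which is continuous in $s$ and functorial in the 1-motive. So each generator of $X'$ has a lift in $B_{\mathbb R}$ of norm $O(N)$. Reducing an integral lift modulo $\Lambda'$, we obtain one in $B$ of norm $O(T^m)$. Therefore $B$ has height $O(T^m)$.

*Conclusion.* A nonzero minor formed from integral bases of $V$ and $B$ has absolute value at least $1$. Replacing $V$ by $V_s$ changes it by at most $T^ce^{-T}$. Hence $\dim(V_s+B_{\mathbb C})\ge\dim(V+B)$.

Firm semistability applies to $B$. Combining (S′) with (4.3.1) gives
$$(DN/m)^{m-\dim B}\le c_0\,T^{(m-\dim B)(m-v)/m}\le c_0\,(2N)^{m-\dim B}.$$
Since $\dim B<m$, this contradicts $D>2mc_0$. ∎

**4.4.** PROOF of the main theorem. Regard $s_0$ as a point of affine space by means of the generators of $R$. Lift $\mathcal F$ to integer polynomials of size $O(T\log T)$, and add fixed equations of $S$.

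Given a large $\Delta$, choose the largest power of two $N$ for which the size bound $cT\log T$ is at most $\Delta$. By 4.2 and 4.3, Philippon's criterion applies with any positive exponent smaller than $\kappa$. Hence ${\rm tr.deg}\,k\ge\kappa$. This proves (4.1.1), and with it the theorem. ∎

## 5. Proofs of the corollaries

In 5.1 and 5.2 we define 1-motives up to isogeny by their Hodge structures ([D74], 10.1.3). A number field $K$ acts on $H$, and we specify $F$ in each component $H\otimes_{K,\sigma}\mathbb C$. These subspaces have algebraic bases. So by 1.4(1) and 1.2, we need only check (S) for $K$-stable substructures.

**5.1.** PROOF of 0.2. Let $K=\mathbb Q(\alpha)$ be an abstract copy of $\mathbb Q(\tau)$, and write $\alpha_\sigma=\sigma(\alpha)$. Let $H$ have a $K$-basis $e_0,e_1,e_2,e_3$ of weights $0,-1,-1,-2$. Let $F_\sigma$ be spanned by
$$e_0+(\tau+\alpha_\sigma)(e_2-\alpha_\sigma e_1),\qquad e_2-\tau e_1+(\tau^2-\alpha_\sigma^2)e_3 .$$
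Take $V=Ke_0+K(e_2-\alpha e_1)$. The first vector lies in $V_{\mathbb C}$ for all three embeddings. The second does so when $\alpha_\sigma=\tau$. Thus
$$m=12,\qquad v=6,\qquad\delta=3+\tfrac32-4=\tfrac12 .$$

To identify the 1-motive, put $u=\tau^2$, $e_0'=e_0-\alpha^2e_1$ and $e_2'=e_2-\alpha^2e_3$. Then $F_\sigma$ is spanned by
$$e_0'+ue_1-(\tau+\alpha_\sigma)(\tau^2-\alpha_\sigma^2)e_3,\qquad e_2'-\tau e_1+ue_3 .$$
So $G$ is isogenous to $G_0^3$, where $G_0$ is the quotient of $\mathbb C^2$ by $(1,0)$, $(\tau,-u)$ and $(0,1)$. The marked points have components $\exp(ru,a)$ with $r\in\mathbb Q$ and $a\in\mathbb Q(\tau)$.

Let $k$ be the algebraic closure of the field generated by the nine numbers. By the classical formulas, it contains $g_2$, $g_3$, the quasi-periods, $\wp(u)$, $\zeta(u)$, and all Taylor coefficients of $\theta$ at $0$, $\pm u$ and $\pm2u$. It also contains $e^{2\pi ia}$ for every $a\in\mathbb Q(\tau)$.

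The function field of $G_0$ is generated by $\wp(z)$, $\wp'(z)$ and $e^{2\pi it}\theta(z-u)/\theta(z)$. Its pull-back to the universal extension of the elliptic curve has the further function $w-\zeta(z)$. All these functions have expansions over $k$ at the origin and at $(z,t,w)=(-u,0,0)$. Hence $M$ is defined over $k$, and its periods lie in $k$.

Let $B$ be a $K$-stable Hodge substructure. Then ${\rm Gr}_{-1}B$ is zero or everything, because a $K$-line has odd rational dimension. The point $u$ is not torsion, since $\tau$ is cubic. In the first case this forces $B\subset W_{-2}$, so $V\cap B=0$. In the second it forces $B\supset W_{-1}$, so $V+B=H$. Thus $V$ is semistable, and
$${\rm tr.deg}\,k\ge\frac{6\cdot 6}{12\cdot\frac12}=6.\qquad∎$$

**5.2.** PROOF of 0.3. Let $\Phi$ be a primitive CM type. Let $\Phi'$ be obtained from it by replacing one element $\sigma_0$ by $\bar\sigma_0$. Let $H$ have a $K$-basis $e_0,e_1,e_2,e_3$ of weights $0,-1,-1,-2$.

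In the split structure, $F_\sigma$ is spanned by $e_0$, by $e_1$ if $\sigma\notin\Phi$, and by $e_2$ if $\sigma\notin\Phi'$. We modify two components:
$$F_{\sigma_0}=\langle e_0+e_1,\ e_2\rangle,\qquad F_{\bar\sigma_0}=\langle e_0,\ e_1+e_3\rangle .$$
For $V=Ke_0+K(e_1+e_2)$ we find $m=8n$, $v=4n$ and $\dim(V_{\mathbb C}\cap F)=3n-1$. So $\delta=1$.

Neither $H/W_{-2}$ nor $W_{-1}$ splits $K$-linearly. Since $n\ge2$, a splitting would give an element of $K$ with one conjugate equal to $1$ and another equal to $0$. Also, $K(e_1+e_2)$ is not a Hodge substructure of ${\rm Gr}_{-1}H$.

A $K$-stable $B$ violating (S) would be a line in $V$ or a proper subspace containing $V$. The two preceding remarks exclude both. So 0.1 gives the bound $2n$.

Let $\mathfrak u$ consist of the $K$-linear maps that kill $e_2,e_3$ and satisfy
$$e_0\mapsto ae_1+be_3,\qquad e_1\mapsto\bar ae_3\qquad(a,b\in K,\ \bar b=-b).$$
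It is a non-commutative Lie algebra of dimension $3n$, generated by its part of weight $-1$. It is normalized by the Mumford–Tate torus of ${\rm Gr}^WH$, which has dimension at most $n+1$ because $K$ is Galois.

Our $F$ is obtained from the split one by an element of $\exp\mathfrak u_{\mathbb C}$. So the Mumford–Tate group lies in the semidirect product of this torus with $\exp\mathfrak u$. The weight $-1$ quotient of its unipotent Lie algebra is nonzero, because $H/W_{-2}$ does not split. Since $\Phi$ is primitive, that quotient is all of ${\rm Gr}_{-1}\mathfrak u$. Hence the unipotent radical is $\exp\mathfrak u$. ∎

**5.3.** PROOF of 0.4. Let $k$ be the algebraic closure of the field in the statement. Let $G$ be the extension of $A$ by $\mathbb G_m^n$ with functions $e^{t_i}\vartheta(u+u_i)/\vartheta(u)$. Mark the points $\exp(u_j,0)$ to obtain $M$.

On ${\rm Lie}\,\Gamma$ use coordinates $(\eta,u,w,t)$, so that the remaining functions on $\Gamma$ are $\eta$ and $w+{\rm grad}\log\vartheta(u)$. All these functions have expansions over $k$ at $0$ and at the points $(e_j,u_j,0,0)$. Their divisors and polar parts are defined over $\overline{\mathbb Q}$. So $M$ and these coordinates are defined over $k$.

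Let $\lambda_1,\dots,\lambda_g$ be the half of the symplectic basis under which $\vartheta$ is periodic. Let $V$ be spanned by the vectors $(0,\lambda_i,0,0)$ and $(e_j,u_j,0,0)$. Then $V_{\mathbb C}=\{w=t=0\}$ is defined over $k$, and
$$m=2g+2n,\qquad v=g+n,\qquad\delta=g/2 .$$

Since $A$ is simple and the points are independent, every Hodge substructure is contained in $W_{-2}$ or contains $W_{-1}$. Hence it satisfies (S). This argument uses only $A$ and the algebraic points, which are locally constant on a model. So $V$ is firmly semistable, and 0.1 gives the bound $(g+n)/g$. ∎

**5.4.** PROOF of 0.5. Let $K={\rm End}(A)\otimes\mathbb Q$ and $M=A^\mu$. Write $H=H_1(A)\otimes_KH_0$, where $H_0$ is the $K$-space $H_1(A)$ with trivial Hodge structure. Let $V$ be the subspace of symmetric tensors.

The Hodge substructures of $H$ are the $H_1(A)\otimes_KB_0$ with $B_0\subset H_0$. The subspace $V$ meets such a substructure in ${\rm Sym}^2B_0$, which is a proportion $(\dim_KB_0+1)/(2\mu)$ of it. So $V$ is semistable, and firmly so by 1.4(1).

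We have $V_{\mathbb C}\cap F=\bigoplus_\sigma{\rm Sym}^2F_{A,\sigma}$. Therefore
$$m=2n\mu^2,\qquad v=n\mu(\mu+1),\qquad\delta=\sum_ip_iq_i,$$
and 0.1 gives the stated bound. ∎
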